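# Finite-time blow-up for the viscous primitive equations without thermal diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cao, Li and Titi proved that the viscous primitive equations are globally well posed if the temperature diffuses horizontally, or if it diffuses vertically. We show that global regularity fails when it does not diffuse at all. With full viscosity, any Coriolis parameter and no heat source, we construct smooth initial data and a small body force, smooth up to and including the final time, for which the $H^1$ norm of the temperature blows up in finite time.

## 1. Introduction

On $\Omega=\mathbb T^2\times(0,1)$ consider

$$
\begin{gathered}
\partial_t\mathbf v+(\mathbf v\cdot\nabla_H)\mathbf v+w\,\partial_z\mathbf v-\Delta\mathbf v+f_0\mathbf v^\perp+\nabla_Hp=\mathbf f,\\
\partial_zp+\rho=0,\qquad \nabla_H\cdot\mathbf v+\partial_zw=0,\qquad
\partial_t\rho+\mathbf v\cdot\nabla_H\rho+w\,\partial_z\rho=0,
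\end{gathered}\tag{1.1}
$$

with $\partial_z\mathbf v=0$ and $w=0$ at $z=0,1$. The scalar $\rho$ is the temperature of [4]. With this sign convention it acts as a density.

**Known results.** With full viscosity and diffusivity, strong solutions are global (Cao–Titi [9]). Vertical diffusivity alone suffices [10, 5], and so does horizontal diffusivity alone [4]. In both cases the vertical viscosity can also be dropped [6, 7]; see [8, 17] for recent refinements. At the other extreme, inviscid solutions can blow up [3, 18]. Cao, Li and Titi [7] ask which of the intermediate systems are globally regular and which blow up.

All of these global results need some diffusivity. For the non-diffusive equations in two dimensions, local well-posedness under strict stratification [16] and a global stability theorem [15] were proved recently. To my knowledge the large-data problem was open even in two dimensions. No singularity, forced or unforced, was known for the incompressible primitive equations with horizontal viscosity.

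**Theorem.** *Let $f_0\in\mathbb R$, $N\in\mathbb N$ and $\varepsilon_0>0$. There exist $T>0$, $\rho_0\in C_c^\infty(\Omega)$ and $\mathbf f\in C^\infty([0,T]\times\overline\Omega)$ with*
$$\|\rho_0\|_{L^\infty}+\|\mathbf f\|_{C^N}\le\varepsilon_0$$
*such that (1.1) with data $(\mathbf v,\rho)=(0,\rho_0)$ has a unique smooth solution on $[0,T)$, and*
$$\sup_{t<T}\|\mathbf v(t)\|_{C^1}\le\varepsilon_0,\qquad \limsup_{t\uparrow T}\|\partial_z\rho(t)\|_{L^2}=\infty .$$
*The solution is independent of $y$.*

The solution therefore leaves the class of strong solutions of [4], and it does so already in two dimensions. In contrast, the two-dimensional viscous non-diffusive Boussinesq system, which does not assume hydrostatic balance, is globally regular [11, 14].

The force is used essentially, and the density is not stably stratified. The theorem does not decide the case $\mathbf f=0$.

**Mechanism.** At small horizontal scales, $w_{zz}\approx\rho$ in each vertical column. A thin, nearly vertical density front therefore makes $w_x$ large throughout its column, even if its amplitude is tiny. At another height, a weak shear $v_z>0$ combines with this $w_x$ to stretch the fluid at rate $\sqrt{v_zw_x}$. This creates an exponentially thinner front. A weak shear turns the new front upright, and the process repeats.

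Iterating over ever finer layers with summable forces follows Córdoba and Martínez-Zoroa [13]; see also [1]. The quantity $w+\mathcal G\rho$ below is a vertical primitive of the auxiliary function used in [7]. We also use isopycnal coordinates, as in [2], and regularity along material curves, in the spirit of [12].

## 2. Parabolic estimates

All fields depend on $(t,x,z)$. Extend $\mathbf v=(v,\tilde v)$ evenly and $\rho$ oddly to $z\in\mathbb R/2\mathbb Z$. For any vector field, the plain letter denotes its first component. Velocities and forces are always even in $z$, with first component of zero vertical mean. The operator $\mathbb P$ subtracts that mean. Put
$$\partial_z^{-1}=\int_0^z,\qquad w[\mathbf v]=-\partial_x\partial_z^{-1}v,\qquad u[\mathbf v]=(v,w[\mathbf v]).$$
Let $\mathcal G=(-\partial_z^2)^{-1}$ with Dirichlet conditions. Its kernel is $G(z,z')=\min(z,z')(1-\max(z,z'))$. Define
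$$\mathcal N(\mathbf v)=(\partial_t-\Delta)\mathbf v+\mathbb P\big(u[\mathbf v]\cdot\nabla\mathbf v+f_0\mathbf v^\perp\big),\qquad \mathcal F\rho=-(\partial_x\partial_z\mathcal G\rho)\,e_1 .$$
These operators are local in $(t,x)$. We solve
$$\mathcal N(\mathbf v)=\mathcal F\rho+\mathbf f,\qquad \rho_t+u\cdot\nabla\rho=0.\tag{2.1}$$

This gives (1.1) with a periodic pressure and force $\mathbf f-f_0\langle\tilde v\rangle e_1$, where $\langle\cdot\rangle$ is the spatial mean. Since $\frac d{dt}\langle\tilde v\rangle=\langle\tilde f\rangle$, the correction is as smooth and as small as $\mathbf f$.

We write $\|\cdot\|_\beta$ for spatial Hölder norms and $\|\cdot\|_{C^k}$ for space-time norms.

**Lemma 1.** *For smooth data and force, (2.1) has a unique local smooth solution. It continues while $\|\mathbf v\|_1+\|w\|_1+\|\rho\|_1$ is bounded. If a smooth $\rho$ is prescribed, the momentum equation has a smooth solution while $\|\mathbf v\|_1$ is bounded.*

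*Proof.* For $k\ge4$, the standard product and commutator estimates give
$$\|u\cdot\nabla\mathbf v\|_{H^{k-1}}\le C\|\mathbf v\|_1\|\mathbf v\|_{H^k},\qquad
\tfrac d{dt}\|\rho\|_{H^k}\le C\|u\|_1\|\rho\|_{H^k}+C\|\rho\|_1\|\mathbf v\|_{H^{k+1}}.$$
Also $\|\mathcal F\rho\|_{H^{k-1}}\le C\|\rho\|_{H^k}$. Viscosity absorbs $\|\mathbf v\|_{H^{k+1}}$, so the $H^k$ energy estimate closes. Galerkin approximation gives existence, and the same estimate gives continuation. The $L^2$ estimate for a difference gives uniqueness, also among three-dimensional solutions. ∎

Let $\mathcal HF$ solve $(\partial_t-\Delta)\mathcal HF=F$ with zero data, on an interval of length at most $T\le1$. For $0<\gamma\le\frac12$, the heat kernel bounds give
$$\|\mathcal HF\|_{1+\gamma}\le CT^{1/4}\sup_t\|F\|_0,\qquad \|\mathcal HF\|_{2+\gamma}\le C\gamma^{-1}\sup_t\|F\|_\gamma.\tag{2.2}$$
Throughout, $T$ is small in terms of $f_0$.

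If $(\partial_t-\Delta)\mathbf h=\mathcal F\rho+\mathbf E$ and $\rho_t=-\operatorname{div}m$, then
$$
\begin{aligned}
(\partial_t-\Delta)h_z&=\rho_x+E_z,\\
(\partial_t-\Delta)w[\mathbf h]&=\partial_x^2\mathcal G\rho+w[\mathbf E],\\
(\partial_t-\Delta)(w[\mathbf h]+\mathcal G\rho)&=\rho-\mathcal G\operatorname{div}m+w[\mathbf E].
\end{aligned}\tag{2.3}
$$
Set $\mathcal R(\mathbf h,\rho)=(\mathbf h,\ h_z,\ w[\mathbf h]+\mathcal G\rho)$.

**Lemma 2.** *Let smooth fields on $[t_0,t_1]\subset[0,T]$ satisfy*
$$\mathcal N(\mathbf v^1)-\mathcal N(\mathbf v^2)=\mathcal F\rho+\mathbf g,\qquad \rho_t=-\operatorname{div}m,\qquad \|\mathbf v^i\|_{1+\gamma}\le1,$$
*and put $\mathbf h=\mathbf v^1-\mathbf v^2$.*

*(a) We have $\|\mathcal R(\mathbf h,\rho)\|_{1+\gamma}\le C\gamma^{-2}\big(\|\mathcal R(\mathbf h,\rho)(t_0)\|_{1+\gamma}+\sup_t\|(\rho,m,\mathbf g)\|_\gamma\big)$.*

*(b) Suppose $\rho=0$ in the cylinder $\{t'-d^2\le t\le t',\ |x-x'|\le d\}$. Then at $(t',x')$, for every $z$, the derivatives of $\mathbf h$ of order at most $k$ are bounded by*
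$$C_kd^{-C_k}\big(\sup_t\|\mathbf h\|_1+\|\mathbf g\|_{C^{2k+2}}\big).$$
*The constant depends on finitely many derivatives of $\mathbf v^2$ in the cylinder.*

*Proof.* Here $\mathbf E=\mathbf g-\mathbb P(u[\mathbf v^1]\cdot\nabla\mathbf h+u[\mathbf h]\cdot\nabla\mathbf v^2+f_0\mathbf h^\perp)$, so $\|\mathbf E\|_\gamma\le\|\mathbf g\|_\gamma+C\|\mathbf h\|_{1+\gamma}$. Estimate $\mathbf h$ by (2.2) and absorb the last term using the factor $T^{1/4}$. The first and third right-hand sides in (2.3) contain at most one derivative of $(\rho,m,\mathbf E)$, so (2.2) gives (a).

In (b), $\mathbf E$ is local in $x$ and contains at most one derivative of $\mathbf h$. By the tame product estimate, its $C^\beta$ norm on a subcylinder is controlled by the $C^\beta$ norm of $\mathbf g$ and the $C^{\beta+1}$ norm of $\mathbf h$ there. Each application of the interior heat estimate thus gains half a derivative, at the cost of a power of $d$. Iterate, and obtain time derivatives from the equation. ∎

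## 3. Densities described by material curves

Fix $0\le\varphi\in C_c^\infty(0,1)$ with $\int\varphi=1$. A *blob of amplitude $a$* is a function
$$\rho(x,z)=a\int_0^1\varphi(\alpha)\big(\mathbf 1_{z>\eta^-(x,\alpha)}-\mathbf 1_{z>\eta^+(x,\alpha)}\big)\,d\alpha,$$
where $\eta^\pm:\mathbb T\times[0,1]\to(0,1)$ are smooth and $\partial_\alpha\eta^\pm>0$. A blob is smooth, and it vanishes in columns where $\eta^+=\eta^-$. We call the graphs of $\eta^-(\cdot,\alpha)$ *lower curves* and those of $\eta^+(\cdot,\alpha)$ *upper curves*. Write
$$Q=\eta_x,\qquad S=1/Q,\qquad J=\eta_\alpha,\qquad j=J/\sqrt{1+Q^2}.$$
The *thickness* $j$ is the reciprocal of the size of the gradient of the label $\alpha$.

When the curves move with the flow, this representation persists as long as they remain graphs. Then $\eta_t=w-vQ$, and along particles
$$\dot Q=w_x-2v_xQ-v_zQ^2,\qquad \dot S=v_z+2v_xS-w_xS^2,\qquad \dot J=-(v_x+v_zQ)J.\tag{3.1}$$
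Differentiating the representation gives
$$-\partial_x\mathcal G\rho=a\int\varphi(\alpha)\big[G(z,\eta^-)Q^--G(z,\eta^+)Q^+\big]\,d\alpha.\tag{3.2}$$

An absolute constant $K\ge11$ will be determined in §5.6. Put $\theta=1/(4K)$. If $j\ge a^{2K}$, interpolation between the sup norm and the Lipschitz norm gives
$$\Big\|a\int\varphi(\alpha)c(\alpha)\mathbf 1_{z>\eta(x,\alpha)}\,d\alpha\Big\|_\gamma\le Ca^{1-2K\gamma}\sup|c|.\tag{3.3}$$

The next lemma shows that stretching along the curves costs no regularity.

**Lemma 3.** *Let $(\mathbf v,\rho)$ solve (2.1) with $\|\mathbf v\|_1,\|\mathbf f\|_2\le1$. Suppose $\rho$ is the sum of two blobs of amplitudes $1\ge a\ge b$, with thicknesses at least $a^{2K}$ and $b^{2K}$. Suppose that for some $M\ge2$,*
$$|Q|\le\min(M,a^{-2}),\qquad \int\sup_{\rm curves}(v_zQ)_-\,dt\le\log M.$$
*If $\sup_\alpha\|\eta(\cdot,\alpha)\|_{2+\theta}$ and $\|(\mathbf v,w)\|_{2+\theta}$ are initially at most $M$, they remain at most $M^C$.*

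*Proof.* Let $Y_0(t)$ and $Y_1(t)$ be the suprema of $\|Q\|_\theta$ and $\|Q_x\|_\theta$ over all curves and all times up to $t$. Put $A(t)=1+\sup(v_zQ)_-$. The horizontal distance between two particles on one curve contracts at rate at most $A$. Restricting a function to a curve costs a factor $(1+\sup|Q|)^\theta$ in $C^\theta$, and $a(1+\sup|Q|)^{2\theta}\le C$.

By (3.3), $\|\rho\|_\theta\le C$. Hence (2.2) and (2.3) bound $\mathbf v$ and $w+\mathcal G\rho$ in $C^{1+\theta}$ by $M^C$. By (3.2),
$$\|w\|_{1+\theta}\le CaY_0+M^C.$$
Subtract the $Q$ equations of two particles on one curve, using
$$v_z^1Q_1^2-v_z^2Q_2^2=(v_z^1Q_1+v_z^2Q_2)(Q_1-Q_2)+(v_z^1-v_z^2)Q_1Q_2 .$$
This gives $Y_0(t)\le M^C+C\int^tAY_0$. Thus $Y_0\le M^C$ and $\|w\|_{1+\theta}\le M^C$.

We have $G_z=1-z'-\mathbf 1_{z>z'}$ and $G_{z'}=\mathbf 1_{z>z'}-z$. Differentiating (3.2) and using (3.3) yields
$$\|\mathcal F\rho\|_\theta\le M^C,\qquad \|\partial_x^2\mathcal G\rho\|_\theta\le Ca(1+\sup|Q|)^\theta Y_1+M^C.$$
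The first bound gives $\|\mathbf v\|_{2+\theta}\le M^C$. The second line of (2.3) then gives
$$\|w\|_{2+\theta}\le Ca(1+\sup|Q|)^\theta Y_1+M^C.$$
Finally, along particles,
$$\tfrac d{dt}Q_x=w_{xx}-3v_{xx}Q-3v_{xz}Q^2-v_{zz}Q^3-3(v_x+v_zQ)Q_x .$$
Take differences again. The variation of the last coefficient contributes $M^C\|Q_x\|_0$, which is at most $Y_1+M^{C'}$ by interpolation. So $Y_1(t)\le M^C+C\int^tAY_1$, and Gronwall's inequality finishes the proof. ∎

## 4. The inductive scheme

Fix a large $n_0$ and put $T=2^{-n_0}$. For $n\ge n_0$ define
$$t_n=T-2^{-n},\quad \tau_n=2^{-n-4},\quad H_n=\tfrac12+2^{-n},\quad d_n=2^{-n^2},\quad \delta_n=d_{n+1}.$$
Thus $t_{n+1}=t_n+8\tau_n$. Blob $n$ will have size $\delta_n$ and home position $(d_n,H_n)$. Starting from $l_{n_0}=2^{n_0^3}$, set
$$a_n=e^{-l_n},\quad \Lambda_n=e^{l_n^{0.6}},\quad W_n=e^{l_n^{0.7}},\quad \epsilon_n=e^{-l_n^{0.8}},\quad l_{n+1}=\Lambda_n^{10}.$$
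Then $l_n\ge2^{n^3}$. For large $n$, each of
$$1/d_n,\quad l_n,\quad \Lambda_n,\quad W_n,\quad 1/\epsilon_n,\quad 1/a_n,\quad \Lambda_{n+1}\tag{4.1}$$
exceeds any fixed power of its predecessor.

In stage $n$ we drop the index and write $b=a_{n+1}$. Constants are independent of $n$ and $n_0$, and $o(1)$ refers to $n\to\infty$. We write $a^{\beta-}$ for a bound $a^{\beta-o(1)}$; this absorbs fixed powers of $l,\Lambda,W$ and $1/\epsilon$. All cutoffs and monotone transitions are rescalings of fixed smooth ones.

**Bands and translations.** *Band $n$* is $\{|z-H_n|\le\tau_n\}$. Let $\chi_n(z)$ equal $1$ on it and vanish for $|z-H_n|\ge2\tau_n$. Let $c_n(t)$ rise from $0$ to $d_n-d_{n+1}$ on $[t_n+\tau_n,t_n+2\tau_n]$, and return to $0$ on $[t_n+4\tau_n,t_n+5\tau_n]$. Put
$$U^*(t,z)=\sum_{n\ge n_0}\dot c_n(t)\chi_{n+1}(z).$$
This function is smooth on $[0,T]$, and it tends to $0$ in every $C^k$ as $n_0\to\infty$.

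**Initial blobs.** Fix $\kappa^\pm\in C_c^\infty(-1,1)$ with $|\kappa^\pm|\le1$, and with $\kappa^-(\xi)=\xi$, $\kappa^+(\xi)=1$ for $|\xi|\le\frac12$. Let $C_0=1+\max|(\kappa^\pm)'|$. For $n>n_0$, let $\rho_n^0$ be the blob of amplitude $a_n$ with
$$\eta^\pm=H_n+\delta_n\kappa^\pm\big((x-d_n)/\delta_n\big)+a_{n-1}^3\alpha.\tag{4.2}$$
By (4.1), $\sum_{n>n_0}\rho_n^0$ converges in every $C^k$, and it tends to $0$ there as $n_0\to\infty$.

**Stage-$n$ data.** These consist of a velocity $\mathbf v(t_n)$, a blob $\rho_n(t_n)$ of amplitude $a$, and smooth fields $\mathbf V,\mathbf g$ on $[t_n,T]$ that vanish for $t\ge t_n+\tau_n$. We require the following.

- **(H1)** The curves lie in $|z-H_n|\le2\delta_n$, and $\eta^+=\eta^-$ for $|x-d_n|\ge2\delta_n$. They satisfy $Q\ge-C_0$ and $j\ge a^K$. Also $\|\eta\|_{2+\theta},\|(\mathbf v,w)\|_{2+\theta}\le\Lambda$.
- **(H2)** The maximal slope $q=\max Q$ is at least $l$. Every point with $Q\ge q/2$ lies on a lower curve over $I=\{|x-d_n|\le1/l\}$ and has $j\le a^{10}$. Over $I$, all lower curves have $Q\ge\frac12$.
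- **(H3)** For all $k$, $\|\mathbf V\|_{C^k}\le B_kq^{-2}$ and $\|\mathbf g\|_{C^k}\le B_kal^4$. At time $t_n$, $\|\mathcal R(\mathbf v-\mathbf V,\rho_n)\|_{1+1/l}\le al^4$.

The constants $B_k$ are fixed in §6.1.

Such data exist for $n=n_0$, with $\mathbf v=\mathbf V=\mathbf g=0$. In (4.2), replace $a_{n-1}^3$ by $a^{10}$, and add to $\eta^-$ the function
$$l^{-1}\Theta(l^3(x-d_n))\,\kappa^+((x-d_n)/\delta_n).$$
Here $\Theta$ is smooth and odd, $\operatorname{supp}\Theta'\subset[-1,1]$, and $0\le\Theta'\le\Theta'(0)=1$. Then $q=l^2+1$, and (H3) follows from (3.2).

Given a shear $U(t,z)$, the *stage-$n$ solution* is the solution of (2.1) with data $(\mathbf v(t_n),\rho_n(t_n)+\rho^0_{n+1})$ and force
$$\mathbf f^n=\mathcal N(\mathbf U)+\mathbf g,\qquad \mathbf U=\mathbf V+(U^*+U)e_1.$$
We call its two transported blobs the *pump* $\rho_n$ and the *target* $\rho_{n+1}$.

**Proposition 4.** *Given stage-$n$ data, there is a shear $U$, supported in $t_n+2\tau\le t\le t_n+5\tau$ and satisfying $\|U\|_{C^k}\le C_kl^{-1/2}$ for all $k$, whose stage-$n$ solution is smooth on $[t_n,T]$. Moreover:*

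1. *We have $\|\mathbf v-\mathbf U\|_{1+1/l}\le al^C$. The pump stays in $|x-d_n|\le3\delta_n$. The target stays in $|x-d_{n+1}-c_n(t)|\le2\delta_{n+1}$ and has $j\ge b^K$. Both stay in their bands.*
2. *At $t_{n+1}$, the target and the velocity satisfy (H1) and (H2) with index $n+1$. The $C^{2+\theta}$ norms are at most $a^{-C}$, and the target's maximal slope is at most $W$.*
3. *At some time in $[t_n,t_{n+1}]$, $\|\partial_z\rho_{n+1}\|_{L^2}\ge1/b$.*

## 5. Proof of Proposition 4

### 5.1. Standing estimates

We argue by continuity. Assume that up to the current time:

- the solution is smooth and $\|\mathbf v\|_{1+1/l}\le1$;
- all curves are graphs in their bands, with $|Q|\le a^{-2}$;
- the two thicknesses are at least $a^{2K}$ and $b^{2K}$.

Each of these bounds will be improved. Together with (5.2) below, they allow continuation by Lemma 1. The slope bounds within each step are obtained by continuity in the same way. Each piece of $U$ will depend only on the solution at earlier times.

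Put $\mathbf h=\mathbf v-\mathbf U$. By (3.3), $\|\rho_n\|_{1/l}\le Ca$ and $\|\rho_{n+1}\|_{1/l}\le b^{1/2}$. Lemma 2(a) gives
$$\|\mathcal R(\mathbf h,\rho)\|_{1+1/l}\le al^C,\qquad\text{so}\qquad |u[\mathbf h]|+|\nabla h|+|\nabla h_z|\le al^C.\tag{5.1}$$
By (3.2), with only the pump's curves in the integral,
$$\partial_xw[\mathbf h]=a\int\varphi\,\big[G(z,\eta^-)Q^--G(z,\eta^+)Q^+\big]\,d\alpha+O(al^C).\tag{5.2}$$
On the two bands, $G=\frac14+o(1)$ and $U_z^*=0$. We use three further observations.

*Positions.* Our shear will satisfy $\int\sup|U|\,dt\le C/l$. Apart from the translation $c_n$, every particle on the curves therefore moves by $O(1/l)$. This gives the assertions about positions in part 1 and in (H1).

*Small deformations.* If $\int\sup|\nabla u|\,dt\le\beta$ on a band, then tangent angles and $\log j$ change there by $O(\beta)$.

*Lower slope bounds.* The pump's upper curves will always have $Q\le a^{0-}$. While $Q\ge-2C_0$, (5.2) gives $\partial_xw[\mathbf h]\ge-a^{1-}$. Then (3.1) gives $\dot Q\ge-o(1)(1+Q^2)$. Consequently $Q\ge-2C_0$ persists, and
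$$\arctan Q\text{ decreases by at most }o(1)\text{ along any particle.}\tag{5.3}$$

### 5.2. Tilting the pump slowly

On $[t_n,t_n+2\tau]$ take $U=0$. Then $|\nabla u|\le Cq^{-2}$ on both bands, so angles change by $O(q^{-2})$. At the end of this interval the target is in the pump's column. The pump's maximal slope is $q'=(1+o(1))q$, attained at some height $z_*$.

Put $T_1=t_n+3\tau$. Let $\phi$ rise from $0$ to $1$ on $[T_1-\tau,T_1]$, and take
$$U=\dot\phi(t)\chi_n(z)\Big[-\Big(\frac1{q'}-\epsilon\Big)(z-z_*)+\frac\epsilon3(z-z_*)^3\Big].$$
While $Q\le2/\epsilon$, we have $|w_x|\le a^{1-}$. The total deformation is then $o(1)$, and slopes at most $2$ stay at most $3$. For the other pump particles, (3.1) gives
$$S(t)=S(T_1-\tau)-\phi(t)\Big(\frac1{q'}-\epsilon\Big)+\phi(t)\epsilon(z-z_*)^2+O(a^{1-}).\tag{5.4}$$
This improves the bound $Q\le2/\epsilon$. It also gives $\int\sup|v_zQ|\,dt\le C\log(1/\epsilon)$. Lemma 3 with $M=\epsilon^{-C}$ yields
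$$\|\eta(T_1)\|_{2+\theta}\le a^{0-}.\tag{5.5}$$

At $T_1$, let the maximal slope be $1/\epsilon'$, attained at the point $p_0=(x_0,z_0)$. By (5.4), $\epsilon'=\epsilon+O(a^{1-})$. Assign to each pump particle the number
$$\Sigma=S(T_1)-\epsilon'\ge0,$$
with $\Sigma=\infty$ if $Q(T_1)\le0$. Call it a *core particle* if $\Sigma\le2a$.

Particles with $Q(t_n)<q/2$, including all those on upper curves, have $Q(T_1)\le2q$ by (5.4). Thus any particle with $Q(T_1)\ge1/(3\epsilon)$ is on a lower curve, started over $I$, and has $J(T_1)\le a^9$.

**Lemma 5.** *Let $p=(x,z)$ be a core particle at time $T_1$.*

*(a) Each lower curve meets the column of $p$ within distance $a^9$ of $p$. On its arc over $|x'-x|\le a^{1-\theta/2}$, we have $|\Sigma-\Sigma(p)|\le a^{1+\theta/8}$.*

*(b) We have $|z-z_0|\le a^{\frac12-}$ and $|x-x_0-\epsilon'(z-z_0)|\le a^{1-}$.*

*Proof.* (a) Consider the maximal interval of labels, containing that of $p$, on which $Q(x,\cdot)\ge1/(3\epsilon)$. There $J\le a^9$. The difference of two of these curves has one sign on $\mathbb T$, has size at most $a^9$ at $x$, and has second derivative at most $a^{0-}$. Its derivative at $x$ is therefore at most $a^4$ in size. Hence the interval is all of $[0,1]$, and the slopes in this column agree to within $a^4$.

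On each lower curve, $F=1/\epsilon'-Q$ is nonnegative, with $\|F\|_{1+\theta}\le a^{0-}$ and $F(x)\le a^{1-}$. Taylor's formula at distance $a^{1/(1+\theta)}$ gives $|F'(x)|\le a^{\theta/(1+\theta)-}$. A second use of Taylor's formula proves (a).

(b) By (5.4), all core particles, including the one at $p_0$, satisfy $|z-z_*|\le a^{\frac12-}$. Follow the curve through $p_0$ to the column of $p$. Both ends of this arc started over $I$, so $Q\ge\frac13$ on it. It is therefore a graph over $z$, with second derivative at most $a^{0-}$ by (5.5). Taylor's formula and (a) give (b). ∎

### 5.3. The remaining controls

We now make the front almost vertical and hold it still. Its self-induced motion would spoil this, so we predict that motion and cancel it. Put
$$s=a/W,\qquad T_2=T_1+W^{-3},\qquad T_3=T_2+2W^{-3}.$$

At time $T_3$ we will choose, in §5.5:

- a point $x_c$ with $|x_c-x_0|\le a^{1-}$;
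- a time $T_4\in[T_3,T_3+\Lambda^{-9}]$;
- a function $\sigma(t)\ge0$, supported in $[T_3,T_4]$, with $\|\sigma\|_{C^k}\le C_kW^{-1/2}$.

Nothing before $T_3$ depends on these choices. Put $T_5=T_4+2W^{-3}$.

Let $p_1=(x_0,z_1)$ lie on the target's lower curve $\alpha=0$ at time $T_2$. Set $U^\circ=\sigma\chi_{n+1}(z)(z-z_1)$. Define the predictor $\mathbf h^\circ$ by the linear problem
$$(\partial_t-\Delta+\mathcal L)\mathbf h^\circ=\mathcal F\rho(T_2),\qquad \mathbf h^\circ(T_2)=\mathbf h(T_2),$$
where
$$\mathcal L\mathbf h=\mathbb P\big[\partial_x\big(U^\circ\mathbf h-U_z^\circ(\partial_z^{-1}h)e_1\big)+f_0\mathbf h^\perp\big].$$
By (2.2), $\|\mathbf h^\circ\|_1\le al^C$.

Before $T_3$, the field $\partial_t\mathbf h^\circ$ solves a homogeneous heat equation with a constant-coefficient Coriolis term, so it is smoothed. After $T_3$, we differentiate the equation in time and use (2.2) inductively. This gives
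$$\|\partial_t^k\mathbf h^\circ\|_1\le C_kaW^{C_k}\qquad(t\ge T_3-W^{-3}).\tag{5.6}$$

Let $p_c=(x_c,Z(T_3))$ lie on the same target curve at time $T_3$. The points $p_0,p_1,p_c$ are fixed in space. With $w^\circ=w[\mathbf h^\circ]$, define $Z$ by
$$\dot Z(t)=w(T_3,p_c)+w^\circ(t,p_c)-w^\circ(T_3,p_c).$$

Let $S_0(t)$ decrease from $\epsilon'$ to $s$ on $[T_1,T_2]$, stay constant until $T_4+W^{-3}$, and increase back to $\epsilon'$ by time $T_5$. Let $\zeta(t)$ equal $1$ on $[T_3,T_4]$ and vanish at distance at least $W^{-3}$ from that interval. On $[T_1,T_5]$ take
$$
\begin{aligned}
U={}&\chi_n(z)\Big\{\dot S_0(z-z_0)-\zeta\big[h^\circ(t,p_0)+h_z^\circ(t,p_0)(z-z_0)\big]\Big\}\\
&+\chi_{n+1}(z)\Big\{\sigma(z-Z)-\zeta h^\circ(t,p_1)\Big\}.
\end{aligned}
$$
Finally, on $[t_n+4\tau,t_n+5\tau]$, use a multiple of $\chi_{n+1}$ to translate the target by $d_n-x_c=O(1/l)$. By (4.1) and (5.6), all pieces of $U$ satisfy the required bounds.

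We will show that the pump has $Q\le2/s$, so that $|w_x|\le CW$. Under this bound, the target's deformation up to $T_3$ is $o(1)$. In particular $|Z-z_1|\le a^{1-}$.

**Accuracy of the predictor.** On $[T_2,T_4]$ we claim that
$$\big\|\mathcal R\big(\mathbf h-\mathbf h^\circ,\ \rho-\rho(T_2)\big)\big\|_0\le a^{2-}.\tag{5.7}$$
On this interval $\|U-U^\circ\|_2\le a^{1-}$, and $U^\circ$ vanishes on the pump. Hence $\|u\rho\|_{1/l}\le a^{2-}$. Put
$$\mathbf d=\mathbf h-\mathbf h^\circ,\qquad \varrho=\rho-\rho(T_2)=-\operatorname{div}\int_{T_2}^tu\rho\,dt'.$$
Both vanish at $T_2$. By (5.1),
$$(\partial_t-\Delta)\mathbf d=\mathcal F\varrho-\mathcal L\mathbf d+\mathbf e,\qquad\|\mathbf e\|_{1/l}\le a^{2-}.$$
Since $\mathcal L$ is in divergence form, (2.2) gives $\|\mathbf d\|_{1/l}\le a^{2-}$. The first and third right-hand sides of (2.3), written for $(\mathbf d,\varrho)$, now consist of at most two derivatives of functions of size $a^{2-}$ in $C^{1/l}$. So (2.2) proves (5.7).

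### 5.4. The pump stays still

**Slopes.** On $[T_1,T_5]$ we claim that pump particles satisfy
$$
\begin{cases}|S-S_0-\Sigma|\le o(1)(s+\Sigma)&\text{if }\Sigma\le W^{-2},\\ Q\le2W^2&\text{otherwise.}\end{cases}\tag{5.8}
$$
Assume this with $\frac12$ in place of $o(1)$. Then $Q\le2/S_0$ and $|w_x|\le Ca/S_0\le CW$. On the pump's band, $\int\sup|\nabla v|\,dt\le C\epsilon$.

Particles of the second kind start with $Q\le W^2$. By (3.1) their slopes increase by at most $CW$, which improves the second bound.

For particles of the first kind,
$$|w_x|S^2+|v_x|S\le C(a\epsilon+W\Sigma^2)+al^C(\epsilon+\Sigma)=o(s+\Sigma).$$
It remains to integrate $v_z-\dot S_0$, which is always $O(al^C)$.

- The times outside $[T_3,T_4]$ contribute $O(al^CW^{-3})=o(s)$.
- For non-core particles, $[T_3,T_4]$ contributes $O(al^C\Lambda^{-9})=o(\Sigma)$.
- For core particles on $[T_3,T_4]$, Lemma 5(b) and the formula for $U$ give
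$$|x-x_0|\le a^{1-},\qquad |z-z_0|\le a^{\frac12-}.\tag{5.9}$$
By (5.7), $|v(t,p_0)|+|v_z(t,p_0)|\le a^{2-}$. Taylor's formula and (5.1) then give
$$|v|\le a^{2-},\qquad |v_z|\le a^{\frac32-}\quad\text{at core particles.}\tag{5.10}$$
This contribution is also $o(s)$.

This proves (5.8). The same three cases, together with $\int|\dot S_0|/S_0\,dt\le Cl$, show that $\int_{T_1}^{T_5}\sup|v_zQ|\,dt\le Cl$ on the pump.

In the norm $|x|+|z|/W$, the time integral of $\nabla u$ on the pump's band is bounded. So the flow there is $CW$-bi-Lipschitz on $[T_1,T_5]$, and the pump's thickness stays above $a^{K+1}$.

**The profile.** Put $r_0=a^{2-\theta/4}$. For $t,t'\in[T_3,T_4]$, $|x-x'|\le r_0$ and any labels $\alpha,\alpha'$, the pump satisfies
$$\max\{1,aQ^-(t,x,\alpha)\}\le2\max\{1,aQ^-(t',x',\alpha')\}.\tag{5.11}$$

To prove this, we may assume the left side exceeds $2$. By (5.8), the particle $p$ at $(t,x,\alpha)$ is a core particle. Follow the arc of curve $\alpha'$ given by Lemma 5(a).

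Its centre stays within $CWa^9$ of $p$, and $p$ moves horizontally by at most $a^{2-}$ on $[T_3,T_4]$. Vertical displacements are at most $a^{1-}$, so each half of the arc keeps a height of at least $\frac12a^{1-\theta/2}$. On the arc, $S=(1+o(1))(s+\Sigma(p))$ by (5.8). Each half therefore has width at least $\frac14sa^{1-\theta/2}\gg r_0$. Thus the arc covers $x'$ at time $t'$, and (5.11) follows.

Define
$$\omega(x)=\max\{1,aQ^-(T_3,x,0)\}.$$
By (5.8), (5.9) and (5.11), this function has the following properties.

- It satisfies $\omega\le2W$, and $\omega\ge W/4$ on some interval of length $r_0$.
- It varies by at most a factor $2$ over distances $r_0$.
- It equals $1$ outside $|x-x_0|\le a^{1-}$. In particular $\int_{\mathbb T}\omega\le2$.

On the target's band, for $t\in[T_3,T_4]$, (5.2) and (5.11) give
$$\max\{\omega(x)/10-1,\ -a^{1-}\}\le w_x\le\omega(x).\tag{5.12}$$

### 5.5. Choice of scale and centre

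The profile $\omega$ may have many peaks. We choose a scale beyond which its averages drop.

Let $m(r)$ be the largest average of $\omega$ over an interval of length $r$. Then $m(r_0)\ge W/4$, while $m(r)\le4$ for $r\ge1$. Put $i_*=\lceil2l^{0.4}\rceil$. We have $r_0\Lambda^{i_*}\ge1$ and $l^{i_*}\le\Lambda/4$. So there is a first $i<i_*$ with $m(r_0\Lambda^{i+1})\le m(r_0\Lambda^i)/l$. With $r=r_0\Lambda^i$ and $\mu=m(r)$, we obtain
$$W/\Lambda\le\mu\le2W,\qquad m(\Lambda r)\le\mu/l,\qquad r_0\le r\le a^{1-}.\tag{5.13}$$

There is a point $x_c$ such that $\omega$ has average at least $\mu/20$ on every interval of length at most $r$ containing $x_c$. Suppose not. Take a closed interval of length $r$ with average $\mu$, and cover it by open intervals of length at most $2r$ with averages below $\mu/20$. A finite subcover with overlap at most two has total length at most $10r$. This gives $\mu r\le\mu r/2$, a contradiction.

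In particular $\omega(x_c)\ge\mu/20$, so $|x_c-x_0|\le a^{1-}$. Set
$$\nu^2=\frac{\omega(x_c)}\mu\in\Big[\frac1{20},2\Lambda\Big],\qquad \lambda=\Lambda^{20},\qquad \bar\sigma=\frac{\lambda^2}\mu,\qquad L=\frac{C_*\Lambda^{10}}\nu,$$
where $C_*\ge1$ is an absolute constant chosen below. Starting at $T_3$, let $\sigma$ rise to $\bar\sigma$ in time $\Lambda^{-2}/\lambda$, remain constant for time $L/\lambda$, and fall to zero in time $\Lambda^{-2}/\lambda$. This defines $T_4$ and meets the requirements of §5.3.

By (5.11), all the pump's lower curves meet the column $x_c$ at core particles. There $|\eta_t|=|w-vQ|\le a^{1-}$ by (5.10). The same bound holds on its upper curves, where $|Q|\le2W^2$. The target's contribution is negligible, so $|\partial_t\mathcal G\rho(t,p_c)|\le a^{2-}$. With (5.7), this gives $|w(t,p_c)-\dot Z|\le a^{2-}$.

Put $D=a^{1-\theta/10}$, so that $Da^{1-}=o(r_0)$. For $t\in[T_3,T_4]$ and $|x-x_c|+|z-Z|\le5D$, (5.1) and (5.7) now give
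$$v=\sigma(z-Z)+o(r_0),\qquad w-\dot Z=\int_{x_c}^xw_x\,dx'+o(r_0).\tag{5.14}$$

### 5.6. Stretching the target

In this subsection $c$ and $C$ are absolute constants. In particular they do not depend on $K$.

Rescale time by $\lambda$, so that $\sigma=\bar\sigma$ for $0\le\hat t\le L$. Primes denote $d/d\hat t$. For target particles put $P=\bar\sigma Q/\lambda$. By (3.1),
$$
\begin{aligned}
P'&=w_x/\mu-(\sigma/\bar\sigma)P^2+O(a^{1/2})(1+P^2),\\
(\log J)'&=-(\sigma/\bar\sigma)P+O(a^{1/2})(1+|P|).
\end{aligned}\tag{5.15}
$$
Initially $P=o(1)$. Since $w_x/\mu\le2\Lambda$, (5.3) and (5.15) give $-o(1)\le P\le2\Lambda^{1/2}$. The two transitions of $\sigma$ change $P$ and $\log J$ by $o(1)$. On $[0,L]$,
$$P'\le2\omega/\mu-P^2/2.\tag{5.16}$$

Call a particle *quiet* on a time interval if, on every subinterval $[\hat t_1,\hat t_2]$,
$$\int_{\hat t_1}^{\hat t_2}\frac{\omega(x(\hat t))}\mu\,d\hat t\le\frac{C(1+\hat t_2-\hat t_1)}l.\tag{5.17}$$

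Put $X=(x-x_c)/r$. A particle is quiet if $|X'|\ge\Lambda$ and its speed never drops below half of an earlier value. To see this, cut its path into pieces of $X$-length $\Lambda$ and use (5.13). The first piece contributes at most $1/l$. Each later piece contributes at most $2/l$ times the time spent in the preceding piece.

If a particle is quiet on $[L-l^{1/2},L]$, then
$$P(L)\le Cl^{-1/2}.\tag{5.18}$$
Indeed, $\tilde P=P-2\int_{L-l^{1/2}}^{\hat t}\omega/\mu$ satisfies $\tilde P'\le-\tilde P^2/2$ whenever it is positive.

**Non-central particles.** At $T_3$, over $|x-x_c|\le\delta_{n+1}/4$, the target's curves satisfy
$$z-Z=(1+o(1))(x-x_c)+O(a^3)\ \ \text{(lower)},\qquad z-Z=(1+o(1))\delta_{n+1}\ \ \text{(upper)}.$$
Call a particle *central* if it is on a lower curve and $|x-x_c|\le D$ at $T_3$.

On $[T_3,T_4]$, $z-Z$ changes by at most $a^{1-}$, and $\dot x=\sigma(z-Z)+O(a^{1-})$. The upper particles just described therefore have almost constant speed $X'\ge\Lambda$ on $[0,L]$. All other non-central particles start with $|z-Z|\le C|x-x_c|$, so they stay in $|x-x_c|\ge D/2$, where $\omega=1$. Thus every non-central particle is quiet on $[0,L]$.

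**Central particles.** These stay in the region where (5.14) holds. Put
$$Y=\frac{\bar\sigma(z-Z)}{\lambda r},\qquad e=\frac{r_0}r\in[a^2,1].$$
By (5.12), (5.14) and the choice of $x_c$,
$$X'=(\sigma/\bar\sigma)Y+o(e),\qquad \operatorname{sgn}(X)Y'\ge c\min(|X|,1)-o(e),\qquad |Y'|\le2\Lambda|X|+o(e).$$

Let $\hat t_0\in[0,L]$ be the first time at which $|X|\ge e/2$, and put $\hat t_0=L$ if there is none. When there is such a time, $\operatorname{sgn}(X)Y\ge-o(e)$ at $\hat t_0$. For $\hat t_0>0$ this follows from the sign of $X'$. For $\hat t_0=0$ it follows from the shape of the lower curves at $T_3$, since the first transition changes $X$ by only $o(|X|+e)$.

Suppose $X(\hat t_0)\ge e/2$; the other sign is symmetric. While $X\ge e/4$ we have $Y'\ge c\min(X,1)$, so $X$ never falls below $e/4$. After one unit of time, $Y\ge ce$, $Y$ is increasing, and $X'=(1+o(1))Y$.

The sum $X+Y$ then grows exponentially until $X\ge1$. This takes time at most $C(1+\log(1/e))\le Cl$. Afterwards $Y'\ge c$. Hence the particle is quiet from time $\hat t_0+C\Lambda$ onward.

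Before $\hat t_0$ we have $|x-x_c|\le r_0$. There $\omega/\mu\le2\nu^2$ and $w_x/\mu\ge\nu^2/25$. By (5.15),
$$P\ge c\nu\qquad\text{for }C\le\hat t\le\hat t_0.\tag{5.19}$$

**The steepest points are thin.** At $\hat t=L$, a particle on a lower curve with $|X|<e/4$ is central and has never left $|X|<e/2$. Such particles exist because the curves are graphs. Hence $\max P\ge c$ at $T_4$.

By (5.18), every particle with $P\ge\frac14\max P$ at $T_4$ is central and has $\hat t_0\ge L-C\Lambda$. Recall that $L\ge\Lambda^9$ and $\nu L=C_*\log(1/b)$. By (5.15) and (5.19), a large absolute $C_*$ ensures that
$$J\le b^{11}\ \text{ at }\hat t=L\text{ and at }T_4,\ \text{ for central particles with }\hat t_0\ge L-C\Lambda.\tag{5.20}$$

**No point is too thin.** Every target particle satisfies
$$\int_0^L\frac\omega\mu\,d\hat t\le2\nu^2L+C\Lambda^2+\frac{CL}l\le C\nu^2L.$$
By (5.16), $\int_0^LP^2\le C\nu^2L$. By the Cauchy–Schwarz inequality, $\int_0^L|P|\le C\nu L$. Thus $j\ge b^{K-1}$ on $[T_3,T_4]$ for an absolute constant $K\ge11$. This fixes $K$.

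### 5.7. End of the stage

After $T_5$, the pump has $Q\le3/\epsilon$, and $|\nabla u|\le a^{1-}$ on both bands. On the target's band, $\int_{T_4}^T\sup|\nabla u|\,dt\le CW^{-2}$. All the standing assumptions have now been improved, so the solution exists up to $T$ and part 1 holds.

At $T_4$, the target's maximal slope $(\mu/\lambda)\max P$ lies between $W\Lambda^{-22}$ and $W/2$. It is therefore much larger than $l_{n+1}$. Later deformation changes comparable slopes, and all thicknesses, by a factor $1+o(1)$.

The final translations bring the central particles within $CD\le1/l_{n+1}$ of $d_{n+1}$. Together with (5.20) and (5.3), this gives (H2) at $t_{n+1}$, and $Q\ge-C_0$.

On the target's band, $v_z\ge-o(1)$, and $v_z\ge-a^{1-}$ after $t_n+\tau$. Since also $v_z\le o(1)$ and $Q\ge-C_0$, we have $(v_zQ)_-\le1$ on the target. On the pump, the time integral of $\sup|v_zQ|$ is at most $Cl$. Lemma 3 with $M=a^{-C}$ completes part 2.

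Finally, at $\hat t=L$, (5.20) applies to every lower curve over $|x-x_c|<r_0/4$. The upper curves lie at distance about $\delta_{n+1}$ above them. In these columns $\rho_{n+1}$ rises from $0$ to $b$ over a height of at most $b^{11}$. Therefore
$$\|\partial_z\rho_{n+1}\|_{L^2}^2\ge\tfrac12r_0b^{-9}\ge b^{-2}.$$
This is part 3. ∎

## 6. Proof of the theorem

### 6.1. Passing to the next stage

Let $\mathbf v^n$ be the stage-$n$ velocity, and put $l'=l_{n+1}$. We separate the target's own velocity from the rest. With the pump $\rho_n$ prescribed, solve
$$\mathcal N(\bar{\mathbf v})=\mathcal F\rho_n+\mathbf f^n,\qquad\bar{\mathbf v}(t_n)=\mathbf v^n(t_n).$$
By Lemmas 1 and 2(a), $\bar{\mathbf v}$ exists up to $T$ and $\|\bar{\mathbf v}-\mathbf U\|_{1+1/l}\le a^{1/2}$.

Now apply Lemma 2(a) to $\mathbf v^n-\bar{\mathbf v}$ with $\gamma=1/l'$. The initial term is $O(b)$ by (3.2), and the source terms are $O(b)$ by (3.3). Hence
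$$\|\mathcal R(\mathbf v^n-\bar{\mathbf v},\rho_{n+1})\|_{1+1/l'}\le b(l')^3.\tag{6.1}$$

Let $\chi(x)$ equal $1$ for $|x-d_{n+1}|\le d_{n+1}/4$ and vanish for $|x-d_{n+1}|\ge d_{n+1}/2$. Let $\vartheta(t)$ equal $1$ until $t_{n+1}+\tau_{n+1}/2$ and vanish after $t_{n+1}+\tau_{n+1}$. As stage-$(n+1)$ data take $\chi\mathbf v^n(t_{n+1})$, the target, and
$$\mathbf V=\vartheta\chi\bar{\mathbf v},\qquad
\mathbf g=\vartheta\big[\mathcal N(\chi\mathbf v^n)-\mathcal N(\chi\bar{\mathbf v})-\mathcal F\rho_{n+1}-\mathcal F\rho^0_{n+2}\big].$$

Conditions (H1) and (H2) follow from Proposition 4 and (4.1). We check (H3).

On $[t_{n+1}-\tau_n,t_{n+1}+\tau_{n+1}]$, the stage-$n$ fields $\mathbf U$ and $\mathbf f^n$ vanish. The support of $\chi$ is far from the pump. Lemma 2(b), with $\mathbf v^2=0$, bounds the derivatives of $\bar{\mathbf v}$ near this support by $C_kd_n^{-C_k}a^{1/2}$. This gives $\|\mathbf V\|_{C^k}\le B_kW^{-2}$.

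The first three terms in $\mathbf g$ cancel outside $\operatorname{supp}\chi'$. On that set, Lemma 2(b) and (6.1) apply. The fourth term is $O(b)$ in every $C^k$. So $\|\mathbf g\|_{C^k}\le B_kb(l')^4$.

These constants $B_k$ come only from Lemma 2(b), (4.1) and the fixed profiles and cutoffs. They do not depend on the constants assumed at stage $n$. The last bound in (H3) follows from (6.1) and
$$\mathcal R(\chi\mathbf h,\rho_{n+1})=\chi\,\mathcal R(\mathbf h,\rho_{n+1})-(0,0,\chi'\partial_z^{-1}h).$$

For $n_0$ large, the induction therefore continues indefinitely. By uniqueness,
$$\text{the stage-}(n+1)\text{ solution equals }(\chi\mathbf v^n,\ \rho_{n+1}+\rho^0_{n+2})\text{ while }\vartheta=1.\tag{6.2}$$

### 6.2. Gluing

Define blob $m$ to be $\rho_m^0$ for $t\le t_{m-1}$, the target of stage $m-1$ on $[t_{m-1},t_m]$, and the pump of stage $m$ afterwards. Blob $n_0$ is a pump from time $0$. Let $\rho$ be the sum of all the blobs. Then $\rho(0)\in C_c^\infty(\Omega)$.

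Let $\psi_n(x)$ equal $1$ for $|x|\le\frac32d_n$ and vanish for $|x|\ge2d_n$. Let $\beta_n(t)$ rise from $0$ to $1$ on $[t_n+\tau_n/4,t_n+\tau_n/2]$, except that $\beta_{n_0}\equiv1$. Define
$$\mathbf v=U^*e_1+\sum_{n\ge n_0}(\beta_n\psi_n-\beta_{n+1}\psi_{n+1})(1-\psi_{n+2})(\mathbf v^n-U^*e_1),\qquad \mathbf f=\mathcal N(\mathbf v)-\mathcal F\rho .$$
The sum is finite on compact subintervals of $[0,T)$, and $\mathbf v(0)=0$.

Say that a point is *near blob $m$* if $|x-d_m-c_{m-1}(t)|\le4\delta_m$, where $c_{n_0-1}=0$. By the supports of the cutoffs and (6.2), near blob $m$ the pair $(\mathbf v,\rho)$ equals:

- $(U^*e_1,\rho_m^0)$ for $t\le t_{m-1}$, when $U^*$ vanishes on band $m$;
- the stage-$(m-1)$ solution for $t_{m-1}\le t\le t_m$;
- the stage-$m$ solution for $t\ge t_m$.

So the transport equation holds exactly. In these regions, $\mathbf f$ is either $\mathcal N(U^*e_1)-\mathcal F\rho_m^0$ or one of the forces $\mathbf f^n$.

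At points near no blob, $\rho=0$. Wherever the $n$th summand is present there, Lemma 2(b) with $\mathbf v^2=\mathbf U$ bounds its $C^k$ norm by $C_kd_n^{-C_k}l_n^{-1/2}$. For $n=n_0$ and $t$ near $0$, first extend the solution by zero to negative times. This extension is smooth away from the blobs, because the equations are local in $x$.

Combining the cases gives, for every $k$,
$$\|\mathbf f\|_{C^k([0,T)\times\overline\Omega)}\le C_k\Big(\|U^*\|_{C^{k+2}}+\sum_{n>n_0}\|\rho_n^0\|_{k+1}+\sum_{n\ge n_0}d_n^{-C_k}l_n^{-1/2}\Big).$$
The right side is finite and tends to $0$ as $n_0\to\infty$. Hence $\mathbf f$ extends smoothly to $[0,T]$, with $C^N$ norm as small as we wish.

By Proposition 4(1), $\sup_t\|\mathbf v\|_1$ also tends to $0$ as $n_0\to\infty$, and so does $\|\rho(0)\|_{L^\infty}$. The blobs lie in disjoint bands, so Proposition 4(3) gives times tending to $T$ at which
$$\|\partial_z\rho\|_{L^2}\ge1/a_{n+1}\longrightarrow\infty.$$
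Uniqueness follows from Lemma 1. ∎
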